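\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bfn}{\mathbf{n}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{hypothesis}[equation]{Hypothesis}

\title[Convolution estimates in arbitrary co-dimension]{Convolution estimates for surfaces\\ of arbitrary co-dimension}
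\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20 (Primary) 42B10, 44A12 (Secondary)}

\begin{document}
\begin{abstract}
We determine all $L^p\to L^q$ bounds, endpoints included, for averages over an arbitrary quadratic surface.
The same argument gives the endpoint bounds for the affine invariant measure on every polynomial surface, and the sharp Stein--Tomas theorem for every system of bilinear forms.
\end{abstract}
\maketitle

\section{Introduction}

Let $d,n\ge1$, let $P=(P_1,\dotsc,P_n)$ be a tuple of linearly independent real quadratic forms on $\R^d$, and put $I=[-1,1]^d$.
We ask for which exponents the averaging operator
\begin{equation}\label{eq:T}
Tf(x):=\int_I f\bigl(x+(t,P(t))\bigr)\dif t,\qquad x\in\R^{d+n},
\end{equation}
maps $L^p$ to $L^q$.
This always happens for $p=q$ and never for $p>q$, so we assume $1\le p<q\le\infty$.

A \emph{body} is a compact convex set with non-empty interior that is symmetric about the origin.
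For a multilinear map $B$, we write $B(U_1,\dotsc,U_j)$ for the convex hull of the image of $U_1\times\dotsb\times U_j$.
Lebesgue measure is denoted by $|\cdot|$.

\begin{theorem}\label{thm:main}
Let $B$ be the symmetric bilinear map with $B(t,t)=P(t)$.
Then, for all $1\le p<q\le\infty$,
\begin{equation}\label{eq:main}
\|T\|_{L^p\to L^q}\sim_{d,n}\sup_{U,V}\frac{|U|^{1/q}\,|V|^{1/p'}}{|B(U,V)|^{1/p-1/q}},
\end{equation}
where the supremum is over all bodies $U,V\subset I$.
\end{theorem}

The implicit constants do not depend on $P$, $p$, or $q$.
Finiteness of the right-hand side is a question in linear algebra.

\begin{corollary}\label{cor:polygon}
The operator $T$ maps $L^p$ to $L^q$ if and only if, for all orthonormal bases $(e_i)$, $(e'_j)$ of $\R^d$ and $(e''_l)$ of $\R^n$, and all $\alpha,\beta\in[0,\infty)^d$,
\begin{equation}\label{eq:weights}
\Bigl(\frac1p-\frac1q\Bigr)\sum_{l=1}^n\gamma_l\le\frac1q\sum_{i=1}^d\alpha_i+\frac1{p'}\sum_{j=1}^d\beta_j,
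\end{equation}
where $\gamma_l:=\min\{\alpha_i+\beta_j : e''_l\cdot B(e_i,e'_j)\ne0\}$.
Together with the diagonal $p=q$, these points $(1/p,1/q)$ form a closed convex polygon with rational vertices.
\end{corollary}

Corollary~\ref{cor:polygon} is deduced in Appendix~\ref{sec:polygon}.

\subsection{Surfaces of higher degree}
Let $N>d$, and let $\Phi:\R^d\to\R^N$ be a polynomial map.
List the degrees of all non-constant monomials in $d$ variables in increasing order.
Let $\kappa_1\le\dotsb\le\kappa_N$ be the first $N$ entries, and let $Q:=\sum_i\kappa_i$.
The determinant
\[
\calA_t:=\det\bigl(D^{\kappa_1}\Phi(t),\dotsc,D^{\kappa_N}\Phi(t)\bigr)
\]
is a $Q$-linear form on $\R^d$, the $i$-th column taking $\kappa_i$ of the arguments.
The affine invariant measure constructed by Gressman \cite{Gre19} has the density
\[
w_\Phi(t):=\inf_{g\in SL_d(\R)}\|\calA_t(g\,\cdot,\dotsc,g\,\cdot)\|^{d/Q},
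\]
where $\|\cdot\|$ is the $\ell^2$ norm of the coefficients.
Up to constants, this is affine arclength for $d=1$ and affine surface area for $d=N-1$.

\begin{theorem}\label{thm:affine}
Let $\Phi:\R^d\to\R^N$ be a polynomial map of degree at most $k$.
If
\begin{equation}\label{eq:segment}
\frac1p-\frac1q=\frac dQ,\qquad \frac NQ\le\frac1p\le1-\frac{N-d}{Q},
\end{equation}
then
\[
\Bigl\|\int_{\R^d}f(\cdot+\Phi(t))\,w_\Phi(t)\dif t\Bigr\|_{L^q(\R^N)}\lesssim_{d,N,k}\|f\|_{L^p(\R^N)}.
\]
If $k\ge\kappa_N$, no other exponents have this property.
\end{theorem}

Next, let $\Phi=(\Phi_1,\dotsc,\Phi_k)$ be \emph{translation-dilation invariant}.
This means that $\Phi_1(t)=t$, that the components of $\Phi_j$ are linearly independent forms of degree $j$, and that, for $j\ge2$, their first partial derivatives lie in the span of the components of $\Phi_{j-1}$.
Let $B_j$ be the symmetric $j$-linear map with $B_j(t,\dotsc,t)=\Phi_j(t)$, and put
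\[
C_j(U,V):=\conv\bigcup_{0<i<j}B_j(\underbrace{U,\dotsc,U}_{i},\underbrace{V,\dotsc,V}_{j-i}),
\qquad
\calM(U,V):=\prod_{j=2}^k|C_j(U,V)|.
\]

\begin{theorem}\label{thm:tdi}
Define $T$ by \eqref{eq:T} with $P=(\Phi_2,\dotsc,\Phi_k)$.
If $k\le3$, or if $q=p'$, then
\begin{equation}\label{eq:tdi}
\|T\|_{L^p\to L^q}\sim_{d,k}\sup_{U,V\subset I}\frac{|U|^{1/q}\,|V|^{1/p'}}{\calM(U,V)^{1/p-1/q}}.
\end{equation}
If $q=p'$, one may restrict the supremum to $U=V$.
\end{theorem}

Theorem~\ref{thm:main} is the case $k=2$.
Let $\sigma$ be the image under $\Phi$ of Lebesgue measure on $I$.
The convex set $C=U\times\prod_jC_j(U,U)$ satisfies $\sigma(C)\ge|U|$.
Hence, in every degree, Oberlin's necessary condition \cite{Obe03}
\[
\sigma(C)\lesssim|C|^{1/p-1/p'}\quad\text{for all convex }C
\]
is also sufficient for $T$ to map $L^p$ to $L^{p'}$.
We do not know whether \eqref{eq:tdi} holds for $k\ge4$ and $q\ne p'$.

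\subsection{Fourier extension}
With $P$ and $B$ as in Theorem~\ref{thm:main}, define
\[
Eg(x,y):=\int_I g(t)e^{2\pi i(x\cdot t+y\cdot P(t))}\dif t,\qquad x\in\R^d,\ y\in\R^n.
\]

\begin{theorem}\label{thm:extension}
Let $2<q<\infty$.
The equivalence
\begin{equation}\label{eq:extension}
\|E\|_{L^2\to L^s_yL^q_x}\sim_{d,n,q}\sup_{W\subset I}\frac{|W|^{1/2-1/q}}{|B(W,W)|^{1/s}},
\end{equation}
with the supremum over bodies, holds in each of the following cases.
\begin{enumerate}
\item $s=q$, and $P(u,v)$ is bilinear in $(u,v)\in\R^{d_1}\times\R^{d_2}=\R^d$.
\item $s=2q$, and $P$ is arbitrary.
\end{enumerate}
\end{theorem}

The case $s=q$ for arbitrary $P$ is not settled here.

\subsection{Relation to previous work}
For curves, $L^p$ improving is well understood.
Christ \cite{Chr98} treated the moment curve, and Tao and Wright \cite{TW03} treated general smooth families of curves up to the boundary of the region of exponents.
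The case $d=1$ of Theorem~\ref{thm:affine} is due to Stovall \cite{Sto10}, after low-dimensional results including \cite{DLW09}.
For $d=N-1$, a restricted weak type version is due to Oberlin \cite{Obe00}.

Much less is known when both the dimension and the co-dimension exceed one.
The strongest bound that \eqref{eq:T} can satisfy has
\[
\Bigl(\frac1p,\frac1q\Bigr)=\Bigl(\frac{d+n}{d+2n},\frac{n}{d+2n}\Bigr),
\]
and surfaces that attain it are called \emph{model surfaces}.
Earlier work on quadratic surfaces mostly concerns this bound.
\begin{center}
\begin{tabular}{ll}
\toprule
Surfaces & Reference\\
\midrule
non-degenerate, $n=1$ & \cite{Lit73}\\
non-degenerate, $n=d$ & \cite{DG91}\\
further families of model surfaces & \cite{Ric97,Obe08}\\
all model surfaces & \cite{Gre23,Gre24}\\
\bottomrule
\end{tabular}
\end{center}

The closest earlier work is Gressman's.
He brought Kakeya--Brascamp--Lieb inequalities into this subject in \cite{Gre21}.
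In \cite{Gre22}, he characterized boundedness on the line
\begin{equation}\label{eq:line}
\frac Np=d+\frac{N-d}{q},
\end{equation}
where $N$ is the ambient dimension, by a testing condition indexed by ellipsoids.
In \cite{Gre23,Gre24}, he used geometric invariant theory to verify such conditions, also in examples of higher order, and characterized model surfaces by semistability.
The polygon in Corollary~\ref{cor:polygon} need not meet the line \eqref{eq:line} except at $(1,1)$.
Theorem~\ref{thm:main} describes the whole polygon, with no non-degeneracy assumption.
One endpoint of \eqref{eq:segment} does lie on \eqref{eq:line}.
There our contribution amounts to verifying the testing condition uniformly over all polynomial surfaces.

Sufficient conditions for $L^2$ extension estimates in higher co-dimension go back to Christ \cite{Chr82} and Mockenhaupt \cite{Moc96}.
For the decoupling problem, the sharp exponents of all quadratic surfaces were found in \cite{GOZZ23}.
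As far as we know, Theorems~\ref{thm:main}, \ref{thm:affine}, \ref{thm:tdi}, and \ref{thm:extension} were previously available only in special cases.

\subsection{Overview of the proof}
The argument has a parallel in the work of Guo and Zorin-Kranich \cite{GZ20} on decoupling.
There, tangent spaces are transverse in the Brascamp--Lieb sense unless the parameters cluster near the zero set of a minor determinant.
Their key point is that this variety never has to be identified: a bound on its degree suffices to reduce to the case of a flat one.
A similar principle holds for averaging operators.

Transversality enters in Section~\ref{sec:transverse}.
Following Guth \cite{Gut10} and Zhang \cite{Zha18}, we attach to a function $f$ a body $K(y)$ at every point $y$.
The average of $f$ over a surface can only be large if the tangent spaces of the surface meet these bodies in large sets.

Fix one of the bodies and, for this discussion, change coordinates so that it is the unit ball $K$.
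The size of $\{v: D\Phi(t)v\in K\}$ is comparable to the reciprocal of the largest $d\times d$ minor of $D\Phi(t)$.
Thus the non-transverse parameters form a sublevel set of these minors.
In \cite{GZ20}, sublevel sets are covered by neighborhoods of graphs at several scales, and the graphs are replaced by their tangent planes.
That costs a factor $\delta^{-\epsilon}$, which we cannot afford at an endpoint.
In Section~\ref{sec:lower-dim}, we instead make the replacement infinitesimally.
At each $t$ we consider the convex set $H_K(t)$ of directions in which the osculating spaces move slowly relative to $K$.
The degree bound alone shows that any set of parameters is no larger than one of these flat sets.
The flat sets provide the bodies $U$ and $V$ in \eqref{eq:main}.

In Section~\ref{sec:general-estimate}, we run this argument for $f$ and for the dual function simultaneously.
This gives a bound for any polynomial surface under a pointwise assumption, Hypothesis~\ref{hyp}, which is verified in Section~\ref{sec:specific}.

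\subsection{Sharpness of the exponents}\label{sec:sharp}
All lower bounds come from standard examples.
For \eqref{eq:tdi}, and hence \eqref{eq:main}, we may assume $U,V\subset\frac12I$.
Let $C:=\prod_{j\ge2}C_j(U,V)$.
Then $P(u+v)-P(u)-P(v)\in2^kC$ for $u\in U$ and $v\in V$.
Let $f$ be the indicator function of
\[
\{(v,P(v)+z): v\in V,\ z\in(2^k+1)C\}.
\]
Taking $t=u+v$ in \eqref{eq:T}, we see that $Tf\ge|V|$ at all points $(-u,-P(u)+z)$ with $u\in U$ and $z\in C$.
Hence $\|Tf\|_q\ge|V|(|U||C|)^{1/q}$, while $\|f\|_p\sim(|V||C|)^{1/p}$.

For \eqref{eq:extension}, take $g=\mathbf 1_W$.
Then $|Eg|\gtrsim|W|$ on a small multiple of $W^\circ\times B(W,W)^\circ$, where $\circ$ denotes the polar body.

For \eqref{eq:segment}, we use that there is a polynomial map $\Phi$ of degree $\kappa_N$ with $w_\Phi>0$ on an open set \cite{Gre19}.
Replacing $\Phi$ by $\lambda\Phi$ multiplies the operator norm by $\lambda^{N(d/Q-1/p+1/q)}$, so $1/p-1/q=d/Q$.
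Testing on small balls gives $N/p\le d+(N-d)/q$, which is the upper bound on $1/p$.
The lower bound follows by duality.

\subsection*{Notation}
Implicit constants depend only on dimensions and degrees, and in Section~\ref{sec:extension} also on $q$.
By John's theorem, every body $K\subset\R^m$ lies between an ellipsoid and its dilate by $\sqrt m$.
In particular, $|K||K^\circ|\sim1$.

Let $0=E_0\subset E_1\subset\dotsb\subset E_k=\R^m$ be subspaces, and normalize the measures on $E_j/E_{j-1}$ so that their product is Lebesgue measure.
If $K_j$ denotes the image of $K\cap E_j$ in $E_j/E_{j-1}$, then
\begin{equation}\label{eq:flag}
\prod_j|K_j|\le\Bigl|\sum_j(K\cap E_j)\Bigr|\le k^m|K|.
\end{equation}
The first inequality follows from Fubini's theorem by induction on $k$.

\section{General surfaces}\label{sec:general}

\subsection{Transversality}\label{sec:transverse}
For a polynomial $\psi$ on $\R^N$, let $Z_\psi:=\{\psi=0,\ \nabla\psi\ne0\}$, and let $\bfn=\nabla\psi/|\nabla\psi|$ be its unit normal.

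\begin{definition}
A \emph{gauge} on $\R^N$ is a family of seminorms of the form
\[
\|v\|_y=\int\int_{Z_\psi}|v\cdot\bfn(z)|\,\varphi(y-z)\dif\calH^{N-1}(z)\dif\mu(\psi),\qquad y\in\R^N,
\]
where $\varphi$ is a bounded, compactly supported probability density, and $\mu$ is a finite measure on polynomials of bounded degree with $\int\deg\psi\dif\mu(\psi)\le1$.
\end{definition}

We use Guth's lemma on large visibility in the following form.

\begin{theorem}[{\cite{Gut10}, see also \cite[Section 2]{Zha18}}]\label{thm:guth}
Let $M(\Box)$ be positive integers assigned to finitely many unit lattice cubes $\Box\subset\R^N$.
There is a random polynomial $\psi$ of degree $\lesssim_N(\sum_\Box M(\Box))^{1/N}$ such that, for each of these cubes,
\[
\Bigl|\Bigl\{v\in\R^N:\ |v|\le1,\ \mathbb E\int_{Z_\psi\cap\Box}|v\cdot\bfn|\dif\calH^{N-1}\le1\Bigr\}\Bigr|\le\frac1{M(\Box)}.
\]
\end{theorem}

In the cited statement, $\psi$ is uniformly distributed in a small ball in the projective space of polynomials.
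By Sard's theorem, it almost surely has no singular zeros, so their omission from $Z_\psi$ is harmless.

\begin{lemma}\label{lem:gauge}
Let $F\ge0$ be continuous and compactly supported, with $\int F\le1$.
There is a gauge whose unit balls $K(y):=\{v:\|v\|_y\le1\}$ satisfy
\[
F(y)\,|K(y)|\lesssim_N1\quad\text{whenever }F(y)>0.
\]
In particular, $K(y)$ is a body for such $y$.
\end{lemma}

\begin{proof}
The claim is invariant under translations and $L^1$-normalized dilations, so we assume that $F$ is supported in $[0,1]^N$.
Divide this cube into cubes $\Box$ of side length $1/R$, and put $M(\Box):=1+\lfloor\sup_\Box F\rfloor$.
If $R$ is large, then $\sum M(\Box)\le3R^N$.
Apply Theorem~\ref{thm:guth}, rescaled by $R$, to obtain a random polynomial $\psi$ of degree $O(R)$.

Add to the law of $\psi$ a unit mass at each of the $NR$ polynomials $y_i-c$ whose zero sets pass through centers of the cubes.
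Let $\mu$ be this measure divided by $C_NR$, so that $\int\deg\psi\dif\mu\le1$.
Let $\varphi$ be the uniform density on $[-1/R,1/R]^N$.
For $y\in\Box$, we have
\[
\|v\|_y\gtrsim|v|+R^{N-1}\,\mathbb E\int_{Z_\psi\cap\Box}|v\cdot\bfn|\dif\calH^{N-1}.
\]
Therefore $|K(y)|\lesssim1/M(\Box)$, and $M(\Box)\ge F(y)$.
\end{proof}

The next lemma is a variant of the wedge product and intersection estimates in \cite{Zha18}.
It will be important that gauges can be combined with bounded rational functions.

\begin{lemma}\label{lem:bezout}
Let $\Omega\subset\R^m$ be open.
Suppose that we are given at most $M$ objects, each of one of the following two kinds:
\begin{enumerate}
\item a polynomial map $\Psi:\R^m\to\R^N$ of degree at most $k$, together with a gauge on $\R^N$;
\item a quotient $\rho$ of two polynomials of degree at most $k$, whose denominator has no zeros in $\Omega$, and with $|\rho|\le1$ on $\Omega$.
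\end{enumerate}
Let $W(s)$ be the set of $v\in\R^m$ such that $\|D\Psi(s)v\|_{\Psi(s)}\le1$ for all objects of the first kind, and $|\partial_v\rho(s)|\le1$ for all objects of the second kind.
Then
\[
\int_\Omega\frac{\dif s}{|W(s)|}\lesssim_{m,M,k}1.
\]
\end{lemma}

\begin{proof}
Each object defines a seminorm of the form $v\mapsto\int|v\cdot\xi|\dif\lambda(\xi)$.
For the first kind, $\lambda$ is the image of $\varphi(\Psi(s)-z)\dif\calH^{N-1}(z)\dif\mu(\psi)$ under $(\psi,z)\mapsto D\Psi(s)^*\bfn(z)$.
For the second kind, it is the unit mass at $\nabla\rho(s)$.
Let $\lambda_s$ be the sum of these measures, and let $W_0\subset W(s)$ be the unit ball of the corresponding seminorm.
We claim that
\begin{equation}\label{eq:wedge}
\frac1{|W_0|}\lesssim_m\int|\det(\xi_1,\dotsc,\xi_m)|\dif\lambda_s(\xi_1)\dotsm\dif\lambda_s(\xi_m).
\end{equation}
If $W_0$ is unbounded, the left-hand side vanishes.
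Otherwise, since both sides transform in the same way under linear maps, we may assume that $W_0$ lies in the Euclidean unit ball and that $|W_0|\sim1$.
Then $\int|v\cdot\xi|\dif\lambda_s(\xi)\ge|v|$ for all $v$.
Hence $\int\dist(\xi,H)\dif\lambda_s(\xi)\ge1$ for every proper subspace $H$.
The absolute value of the determinant is the product of the distances from $\xi_i$ to the span of $\xi_1,\dotsc,\xi_{i-1}$.
Integrating in $\xi_m,\dotsc,\xi_1$ in turn gives \eqref{eq:wedge}.

Now integrate \eqref{eq:wedge} in $s$ and expand each $\lambda_s$.
This gives at most $M^m$ terms.
After reordering the columns, each term is an integral, with respect to $\dif\mu_1(\psi_1)\dotsm\dif\mu_i(\psi_i)$, of
\begin{equation}\label{eq:term}
\int_{\Omega\times Z_{\psi_1}\times\dotsb\times Z_{\psi_i}}J(s,z)\prod_{l\le i}\varphi_l(\Psi_l(s)-z_l),
\end{equation}
where $0\le i\le m$ and
\[
J(s,z)=\bigl|\det\bigl(D\Psi_1^*\bfn(z_1),\dotsc,D\Psi_i^*\bfn(z_i),\nabla\rho_{i+1},\dotsc,\nabla\rho_m\bigr)\bigr|.
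\]
Consider the map
\[
(s,z)\mapsto\bigl((\Psi_l(s)-z_l)_{l\le i},\ (\rho_l(s))_{l>i}\bigr)\in(\R^N)^i\times[-1,1]^{m-i}.
\]
Its source and target have the same dimension.
Splitting the $l$-th copy of $\R^N$ into the tangent and normal spaces of $Z_{\psi_l}$, we see that its Jacobian is $J$.
A preimage of $(h,r)$ with $J\ne0$ is determined by a non-degenerate solution $s$ of the system
\[
\psi_l(\Psi_l(s)-h_l)=0\quad(l\le i),\qquad\rho_l(s)=r_l\quad(l>i).
\]
By B\'ezout's theorem, there are at most $k^m\prod_l\deg\psi_l$ such solutions.
By the area formula, \eqref{eq:term} is at most $(2k)^m\prod_l\deg\psi_l$.
It remains to integrate in the $\psi_l$.
\end{proof}

\subsection{Lower dimensional contributions}\label{sec:lower-dim}
For the rest of Section~\ref{sec:general}, let $N>d$, and let $\Phi:\R^d\to\R^N$ be a polynomial map of degree at most $k$.
We assume that $D\Phi$ is injective at some point, and that the image of $\Phi$ lies in no affine hyperplane.

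The \emph{osculating spaces} are
\[
O_j(t):=\operatorname{span}\{\partial^\gamma\Phi(t):1\le|\gamma|\le j\}.
\]
Thus $O_0=0$, and $O_k=\R^N$ by Taylor's formula.
Let $G_j(t):=O_j(t)/O_{j-1}(t)$, and let $\II_j(u_1,\dotsc,u_j)\in G_j(t)$ be the class of $\partial_{u_1}\dotsm\partial_{u_j}\Phi(t)$.

Choose multiindices $\gamma_1,\dotsc,\gamma_N$ so that, for each $j$, the vectors $\partial^{\gamma_i}\Phi$ with $|\gamma_i|\le j$ form a basis of $O_j$ over the field of rational functions.
Let $\Omega$ be the set of interior points of $I$ at which $\det(\partial^{\gamma_i}\Phi)_i\ne0$.
This set has full measure in $I$.
By Cramer's rule, the same vectors form a basis of $O_j(t)$ for each $t\in\Omega$.

Let $a=\sum_{|\gamma_i|\le j}c_i\,\partial^{\gamma_i}\Phi$ be a smooth section of $O_j$ over $\Omega$.
Then $\partial_ua$ is a section of $O_{j+1}$, and
\[
\partial_ua\equiv\sum_{|\gamma_i|=j}c_i\,\partial_u\partial^{\gamma_i}\Phi\pmod{O_j}.
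\]
The right-hand side depends only on the class of $a(t)$ in $G_j(t)$.
Hence differentiation induces bilinear maps $\R^d\times G_j(t)\to G_{j+1}(t)$, which we write as products.
They satisfy
\begin{equation}\label{eq:product}
u\cdot\II_j(u_1,\dotsc,u_j)=\II_{j+1}(u,u_1,\dotsc,u_j).
\end{equation}

For a body $K\subset\R^N$, let $K_j(t)$ be the image of $K\cap O_j(t)$ in $G_j(t)$, and define
\[
H_K(t):=\{u\in I:\ u\cdot K_j(t)\subset K_{j+1}(t)\text{ for }1\le j<k\}.
\]

\begin{proposition}\label{prop:flat}
For every body $K\subset\R^N$, every gauge on $\R^N$, every $y\in\R^N$, and either choice of sign,
\[
\int_\Omega\frac{\dif t}{\bigl|\{u\in H_K(t):\ \|D\Phi(t)u\|_{y\pm\Phi(t)}\le1\}\bigr|}\lesssim1.
\]
The implicit constant does not depend on $K$ or on the coefficients of $\Phi$.
\end{proposition}

In particular, every measurable $S\subset\Omega$ satisfies $|S|\lesssim\sup_{t\in S}|H_K(t)|$.
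This is the reduction to flat sets described in the overview.

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Choose an inner product on $\R^N$ whose unit ball $K_*$ satisfies $K_*\subset K\subset\sqrt NK_*$, and work in an orthonormal basis for it.
Let $\Pi_j(t)$ be the orthogonal projection onto $O_j(t)$.
Then $\Pi_j=A_j(A_j^*A_j)^{-1}A_j^*$, where $A_j$ has the columns $\partial^{\gamma_i}\Phi$ with $|\gamma_i|\le j$.
So the entries of $\Pi_j$ are quotients of polynomials of degree at most $2Nk$, and they are bounded by $1$ on $\Omega$.

Fix $t\in\Omega$ and $u\in I$, and suppose that all entries of all the matrices $\partial_u\Pi_j(t)$ are at most $N^{-3/2}$ in absolute value.
Then $\partial_u\Pi_j(t)$ maps $K$ into $K$.
For $a\in K\cap O_j(t)$, the function $\Pi_j(\cdot)a$ is a section of $O_j$ with value $a$ at $t$.
Its derivative in the direction $u$ lies in $K\cap O_{j+1}(t)$.
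This shows that $u\in H_K(t)$.

Apply Lemma~\ref{lem:bezout} to the map $y\pm\Phi$ with the given gauge, the entries of the $\Pi_j$, and the coordinate functions $t_1,\dotsc,t_d$.
We have just seen that the set in the denominator contains $N^{-3/2}W(t)$.
\end{proof}

\subsection{The averaging estimate}\label{sec:general-estimate}
For $t\in\Omega$, give $G_1(t)$ the image of Lebesgue measure under $D\Phi(t)$.
Normalize the measures on the other spaces $G_j(t)$ so that the product of all of them is Lebesgue measure on $\R^N$.
For bodies $U,V\subset\R^d$, define
\[
\calN_t(U,V):=\prod_{j\ge2}\bigl|\conv\bigl(\II_j(U,\dotsc,U,V)\cup\II_j(V,\dotsc,V,U)\bigr)\bigr|,
\]
where factors with $G_j(t)=0$ are omitted.
Let $w\ge0$ be a measurable function on $I$.

\begin{hypothesis}\label{hyp}
There is $A<\infty$ such that, for all $t\in\Omega$ and all bodies $U,V\subset I$,
\[
w(t)\,|U|^{1/q}\,|V|^{1/p'}\le A\,\calN_t(U,V)^{1/p-1/q}.
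\]
\end{hypothesis}

\begin{theorem}\label{thm:general}
Let $1\le p<q\le\infty$, and assume Hypothesis~\ref{hyp}.
Then
\[
\Bigl\|\int_If(\cdot+\Phi(t))\,w(t)\dif t\Bigr\|_q\lesssim_{d,N,k}A\,\|f\|_p.
\]
\end{theorem}

\begin{proof}
By monotone convergence, we may assume that $w$ is bounded.
By duality and density, it then suffices to show that
\begin{equation}\label{eq:goal}
\iint F(y)^{1/p}\,G(x)^{1/q'}\,w(t)\dif t\dif x\lesssim A,\qquad y:=x+\Phi(t),
\end{equation}
for continuous, compactly supported probability densities $F$ and $G$.
All double integrals are taken over the pairs $(x,t)\in\R^N\times\Omega$ with $F(y)G(x)>0$.

Apply Lemma~\ref{lem:gauge} to $F$ and to $G$, and denote the unit balls by $K=K(y)$ and $L=L(x)$, respectively.
To each pair $(x,t)$, attach the bodies
\[
U:=\{u\in H_K(t): D\Phi(t)u\in L\},\qquad
V:=\{v\in H_L(t): D\Phi(t)v\in K\}.
\]
They are contained in $I$ and depend measurably on $(x,t)$.
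If $y$ is fixed and $t$ varies, then $K$ is constant and $x=y-\Phi(t)$.
If $x$ is fixed, then $L$ is constant and $y=x+\Phi(t)$.
Proposition~\ref{prop:flat} therefore gives
\begin{equation}\label{eq:two}
\iint\frac{F(y)}{|U|}\dif t\dif x\lesssim1,\qquad\iint\frac{G(x)}{|V|}\dif t\dif x\lesssim1.
\end{equation}
We claim that also
\begin{equation}\label{eq:third}
\iint F(y)\,G(x)\,\calN_t(U,V)\dif t\dif x\lesssim1.
\end{equation}

By definition, $\II_1(V)\subset K_1(t)$ and $U\subset H_K(t)$.
From \eqref{eq:product} and induction on $j$, and from the same argument with the roles exchanged, we obtain
\begin{equation}\label{eq:inclusions}
\II_j(U,\dotsc,U,V)\subset K_j(t),\qquad\II_j(V,\dotsc,V,U)\subset L_j(t).
\end{equation}
We apply \eqref{eq:flag} to the body $K\times L\subset\R^{2N}$ and the subspaces
\[
E_j:=\{(a,b):a-b\in O_j(t)\},\qquad1\le j\le k.
\]
Parametrize $E_1$ by $(\dot x,\dot t)\mapsto(\dot x+D\Phi(t)\dot t,\dot x)$.
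Then $(K\times L)\cap E_1$ becomes
\[
W:=\{(\dot x,\dot t)\in\R^{N+d}:\ \dot x+D\Phi(t)\dot t\in K,\ \dot x\in L\}.
\]
For $j\ge2$, identify $E_j/E_{j-1}$ with $G_j(t)$.
The image of $(K\times L)\cap E_j$ is convex and contains both $K_j(t)$ and $L_j(t)$.
Since $(a,b)\mapsto(a-b,b)$ preserves volume, the measures are normalized as required in \eqref{eq:flag}.
Using \eqref{eq:inclusions}, we find
\[
|W|\,\calN_t(U,V)\lesssim|K||L|\lesssim\frac1{F(y)G(x)}.
\]
Lemma~\ref{lem:bezout}, applied on $\R^N\times\Omega$ to the maps $(x,t)\mapsto x+\Phi(t)$ and $(x,t)\mapsto x$ with our two gauges, gives $\iint|W|^{-1}\dif t\dif x\lesssim1$.
This proves \eqref{eq:third}.

By Hypothesis~\ref{hyp}, the integrand in \eqref{eq:goal} is at most
\[
A\,\Bigl(\frac{F(y)}{|U|}\Bigr)^{1/q}\Bigl(\frac{G(x)}{|V|}\Bigr)^{1/p'}\bigl(F(y)G(x)\calN_t(U,V)\bigr)^{1/p-1/q}.
\]
The three exponents are non-negative and add up to $1$.
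H\"older's inequality, \eqref{eq:two}, and \eqref{eq:third} give \eqref{eq:goal}.
\end{proof}

\section{Specific surfaces}\label{sec:specific}

\subsection{Symmetrization}
Hypothesis~\ref{hyp} involves two bodies, whereas the affine measure and Oberlin's condition involve one.
We pass between the two by a convexity argument of Kempf--Ness type \cite{KN79}.

Let $B:(\R^d)^j\to\R^m$ be symmetric and multilinear.
Then $\calA^B:=\det(B,\dotsc,B)$ is a $jm$-linear form, and we put
\[
c(B):=\inf_{g\in SL_d(\R)}\|\calA^B(g\,\cdot,\dotsc,g\,\cdot)\|.
\]

\begin{lemma}\label{lem:sym}
\leavevmode
\begin{enumerate}
\item\label{it:mid} For bodies $U,V\subset I$, there is a body $W\subset I$ with $|W|^2\sim|U||V|$ such that, for every $B$ as above,
\[
|B(W,\dotsc,W)|^2\lesssim|B(U,\dotsc,U,V)|\,|B(V,\dotsc,V,U)|.
\]
\item\label{it:cap} For all bodies $U_1,\dotsc,U_j\subset\R^d$,
\[
|B(U_1,\dotsc,U_j)|\gtrsim c(B)\prod_{i=1}^j|U_i|^{m/d}.
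\]
\end{enumerate}
\end{lemma}

\begin{proof}
By John's theorem, we may assume that all bodies are ellipsoids.
We represent the image of the unit ball under $g$ by the positive definite matrix $gg^*$.
View $B$ as a linear map on $(\R^d)^{\otimes j}$, and let
\[
\Delta(X_1,\dotsc,X_j):=\det\bigl(B\,(X_1\otimes\dotsb\otimes X_j)\,B^*\bigr).
\]
Let $U_i$ be represented by $X_i=g_ig_i^*$.
By the Cauchy--Binet formula, $\Delta$ is the sum of the squares of the $m\times m$ determinants formed from the vectors $B(g_1e_{i_1},\dotsc,g_je_{i_j})$, where $(e_i)$ is the standard basis.
These vectors and their negatives have a convex hull comparable to $B(U_1,\dotsc,U_j)$.
Hence
\[
|B(U_1,\dotsc,U_j)|^2\sim\Delta(X_1,\dotsc,X_j),\qquad
c(B)^2=m!\inf_{\det X=1}\Delta(X,\dotsc,X).
\]
Consider a curve $X_i(s)=h_ie^{sD_i}h_i^*$ with diagonal matrices $D_i$.
Along it, the same formula writes $\Delta$ as a sum of exponentials with non-negative coefficients.
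So $\Delta$ is log-convex along such curves.

\eqref{it:mid} There are $h$ and $r_1,\dotsc,r_d>0$ such that $X(s):=h\diag(r_i^{2s})h^*$ represents $U$ for $s=0$ and $V$ for $s=1$.
Let $W_0$ be the ellipsoid represented by $X(1/2)$.
Then $|W_0|^2=|U||V|$.
Each vector $\sqrt{r_i}\,he_i$ lies in $U\cup V$, so $W:=d^{-1}W_0\subset I$.
The inequality follows from log-convexity along $s\mapsto(X(s),\dotsc,X(s),X(1-s))$.

\eqref{it:cap} By homogeneity, we may assume $\det X_i=1$ for all $i$.
The $j$-tuples of positive definite matrices of determinant $1$ form a complete, simply connected manifold of non-positive curvature, whose geodesics are curves of the above form.
The set on which $\Delta\le\Delta(X_1,\dotsc,X_j)$ is non-empty, closed, and geodesically convex.
It therefore has a unique point nearest to the tuple of identity matrices.
Since $B$ is symmetric, the set is invariant under permutations of the $j$ entries.
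So the nearest point has the form $(X,\dotsc,X)$, and $c(B)^2\le m!\,\Delta(X_1,\dotsc,X_j)$.
\end{proof}

\subsection{Quadratic and translation-dilation invariant surfaces}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:tdi}]
The lower bounds were proved in Section~\ref{sec:sharp}.
By Taylor's formula, $\Phi(t+s)=\Phi(t)+M_t\Phi(s)$ with a unipotent matrix $M_t$.
Hence $\calN_t$ does not depend on $t$ and can be computed at $t=0$, where $\II_j=j!\,B_j$.
This gives
\[
\calN_t(U,V)\sim\prod_{j=2}^k\bigl|\conv\bigl(B_j(U,\dotsc,U,V)\cup B_j(V,\dotsc,V,U)\bigr)\bigr|.
\]
If $k\le3$, the right-hand side equals $\calM(U,V)$.
Thus Hypothesis~\ref{hyp} holds with $w=1$ and with $A$ comparable to the supremum in \eqref{eq:tdi}, and Theorem~\ref{thm:general} applies.

Now let $k$ be arbitrary and $q=p'$.
Given $U,V\subset I$, Lemma~\ref{lem:sym}\eqref{it:mid} provides $W\subset I$ with $|W|^2\sim|U||V|$ and $\calM(W,W)\lesssim\calN_t(U,V)$.
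Since $1/q=1/p'$, Hypothesis~\ref{hyp} holds with $A$ comparable to the supremum in \eqref{eq:tdi} restricted to $U=V$.
\end{proof}

\subsection{Affine invariant measures}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
We may assume that $w_\Phi$ does not vanish identically.
Then $\Phi$ satisfies the standing assumptions of Section~\ref{sec:lower-dim}.

Fix $t\in\Omega$ with $w_\Phi(t)>0$, so that $\calA_t\ne0$.
For $j<\kappa_N$, the columns of $\calA_t$ of order at most $j$ lie in $O_j(t)$, and there are as many of them as there are multiindices with $1\le|\gamma|\le j$.
Hence $\II_j$ induces an isomorphism $\operatorname{Sym}^j\R^d\to G_j(t)$ for $j<\kappa_N$.
Moreover, $n_j:=\dim G_j(t)$ equals $\#\{i:\kappa_i=j\}$ for all $j$.

The determinant $\calA_t$ is block triangular, so up to sign it is the tensor product of the forms $\calA^{\II_j}$, $1\le j\le\kappa_N$.
The first factor is the determinant on $\R^d$.
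All factors except the last are invariant under $SL_d(\R)$, because this group acts on $\operatorname{Sym}^j\R^d$ with determinant $1$.
It follows that
\[
w_\Phi(t)^{Q/d}\sim\prod_{j=2}^{\kappa_N}c(\II_j).
\]
We have $\sum_{j\ge2}(j-1)n_j=Q-N$ and $\sum_{j\ge2}n_j=N-d$.
By Lemma~\ref{lem:sym}\eqref{it:cap},
\[
\calN_t(U,V)\ge\prod_{j=2}^{\kappa_N}|\II_j(U,\dotsc,U,V)|\gtrsim w_\Phi(t)^{Q/d}\,|U|^{(Q-N)/d}\,|V|^{(N-d)/d}.
\]
Raised to the power $d/Q$, this is Hypothesis~\ref{hyp} with $w=w_\Phi$, $A\lesssim1$, and
\[
\frac1q=\frac{Q-N}Q,\qquad\frac1{p'}=\frac{N-d}Q.
\]
Theorem~\ref{thm:general} gives the estimate at the right endpoint of \eqref{eq:segment}, with the integral restricted to $I$.
To remove this restriction, apply the result to $\Phi(R\,\cdot)$, whose density is $R^dw_\Phi(R\,\cdot)$, and let $R\to\infty$.

The adjoint operator corresponds to $-\Phi$, so duality gives the left endpoint.
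Interpolation gives the rest of \eqref{eq:segment}.
\end{proof}

\subsection{Fourier extension}\label{sec:extension}
A partial Fourier transform turns a bilinear phase into a transport flow, and the phase of $g\otimes\bar g$ is bilinear in suitable coordinates.
Both facts are familiar from the theory of the Wigner transform.
They reduce Theorem~\ref{thm:extension} to a positive operator, to which the method of Section~\ref{sec:general} applies.

\begin{proposition}\label{prop:bilinear}
Let $b:\R^{d_1}\times\R^{d_2}\to\R^n$ be bilinear, with linearly independent components.
Let $I_i=[-1,1]^{d_i}$, and let $E_b$ be the extension operator with $P(u,v)=b(u,v)$.
For $2<q<\infty$,
\[
\|E_b\|_{L^2\to L^q}\lesssim A_b:=\sup_{U\subset I_1,\,V\subset I_2}\frac{(|U||V|)^{1/2-1/q}}{|b(U,V)|^{1/q}}.
\]
\end{proposition}

\begin{proof}
Let $g$ be continuous on $I_1\times I_2$, with $\|g\|_2=1$, and let $\check g(x,v)$ be its inverse Fourier transform in $u$.
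Let $h(x,v)$ be the supremum of $|\check g(\cdot,v)|^2$ over the unit lattice cube containing $x$.
Since $\check g(\cdot,v)$ has Fourier support in $I_1$, the Sobolev embedding on each cube gives $\int h\lesssim1$.

Define $b_yv\in\R^{d_1}$ by $u\cdot b_yv=y\cdot b(u,v)$, and put
\[
\calR\phi(x,y):=\int_{I_2}\phi(x+b_yv,v)\dif v.
\]
We have $E_bg(x,x',y)=\int_{I_2}\check g(x+b_yv,v)e^{2\pi ix'\cdot v}\dif v$.
By the Hausdorff--Young inequality in $x'$, it suffices to show that
\begin{equation}\label{eq:radon}
\iint\bigl(\calR(h^{q'/2})\bigr)^{q-1}\dif x\dif y\lesssim A_b^q.
\end{equation}
By monotone convergence, we may restrict $h$ to finitely many cubes.
Then $h$ has a continuous, compactly supported majorant with integral $O(1)$.
Lemma~\ref{lem:gauge} gives a gauge on $\R^{d_1+d_2}$ with $h(z)|K(z)|\lesssim1$ wherever $h(z)>0$.

We first use the fact that $h$ is constant on unit cubes in $x$.
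Fix $v$ and a unit cube $\Box\subset\R^{d_1}$.
Apply Lemma~\ref{lem:bezout} on $\Box$ to the map $x\mapsto(x,v)$ and to the coordinates of $x$ relative to the center of $\Box$.
It shows that the body $\{\dot x\in I_1:(\dot x,0)\in K(x,v)\}$ has volume $\gtrsim1$ on at least half of $\Box$.
A body in $I_1$ of volume $\gtrsim1$ contains $cI_1$ for some $c\sim1$.
Let $h_0$ be the restriction of $h$ to the set of $z$ with $cI_1\times\{0\}\subset K(z)$.
Then
\[
h(x,v)^{q'/2}\le2\int_{I_1}h_0(x+\tilde x,v)^{q'/2}\dif\tilde x.
\]
Since $\calR$ commutes with translations in $x$, it suffices to prove \eqref{eq:radon} for $h_0$.

For $z$ with $h_0(z)>0$ and $y\in\R^n$, define the bodies
\begin{align*}
V&:=\{\dot v\in I_2:\ (b_y\dot v,\dot v)\in K(z)\},\\
C&:=\{\dot x-b_y\dot v:\ (\dot x,\dot v)\in K(z)\},\\
Y&:=\{\dot y\in\R^n:\ b_{\dot y}V\subset C\}=b(C^\circ,V)^\circ.
\end{align*}
For fixed $(x,y)$ and $z=(x+b_yv,v)$, Lemma~\ref{lem:bezout} gives $\int_{I_2}|V|^{-1}\dif v\lesssim1$.

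For fixed $z$, we claim that $\int_{\R^n}|Y|^{-1}\dif y\lesssim1$.
As in Proposition~\ref{prop:flat}, let $\Pi(y)$ be the projection onto the graph of $b_y$ that is orthogonal with respect to a John ellipsoid of $K(z)$.
For $\dot v\in V$, the vector $a=(b_y\dot v,\dot v)$ lies in $K(z)$, and $\Pi(\cdot)a$ is a section of the family of graphs.
The linear map that defines $C$ sends its derivative $\partial_{\dot y}\Pi(y)a$ to $b_{\dot y}\dot v$.
Hence $\dot y\in Y$ whenever the entries of $\partial_{\dot y}\Pi(y)$ are smaller than a dimensional constant.
The claim follows from Lemma~\ref{lem:bezout}, applied to the entries of $\Pi$.

Since $C\supset cI_1$, the body $U:=cC^\circ$ lies in $I_1$.
By \eqref{eq:flag}, $|V||C|\lesssim|K(z)|$, so $|U|\gtrsim|V|h_0(z)$.
Also, $|Y|\sim|b(U,V)|^{-1}$.
The definition of $A_b$ therefore gives $(|V|^2h_0)^{1/2-1/q}|Y|^{1/q}\lesssim A_b$, or equivalently
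\[
h_0^{q'/2}\lesssim A_b^{q'}\Bigl(\frac{h_0}{|Y|}\Bigr)^{\frac1{q-1}}\Bigl(\frac1{|V|}\Bigr)^{\frac{q-2}{q-1}}.
\]
By H\"older's inequality in $v$, followed by the change of variables $(x,v)\mapsto z$,
\[
\iint\bigl(\calR(h_0^{q'/2})\bigr)^{q-1}\dif x\dif y\lesssim A_b^q\iint\frac{h_0(z)}{|Y|}\dif y\dif z\lesssim A_b^q.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Let $A$ be the supremum in \eqref{eq:extension}.
Only the upper bound remains to be proved.

In the first case, write $P(u,v)=b(u,v)$.
For $W=U\times V$, we have $B(W,W)\subset b(U,V)$.
Hence $A_b\le A$, and Proposition~\ref{prop:bilinear} applies.

In the second case, let $b(u,v):=P(u+v)-P(u-v)=4B(u,v)$.
For $g$ supported in $I$, the function $\tilde g(u,v):=g(u+v)\overline{g(u-v)}$ is supported in $I\times I$, and
\[
E_b\tilde g(x-x',x+x',y)=2^{-d}\,Eg(x,y)\,\overline{Eg(x',y)}.
\]
Therefore
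\[
\|Eg\|_{L^{2q}_yL^q_x}^2\sim\|E_b\tilde g\|_q\lesssim A_b\|\tilde g\|_2\sim A_b\|g\|_2^2.
\]
By Lemma~\ref{lem:sym}\eqref{it:mid} with $j=2$, we have $A_b\lesssim A^2$.
\end{proof}

\appendix
\section{The polygon of exponents}\label{sec:polygon}
We deduce Corollary~\ref{cor:polygon} from Theorem~\ref{thm:main}.
The numbers $\gamma_l$ are finite because the forms $P_i$ are linearly independent.

Suppose that the supremum in \eqref{eq:main} is finite.
Let $U$ and $V$ be the ellipsoids with semi-axes $\delta^{\alpha_i}e_i$ and $\delta^{\beta_j}e'_j$, where $0<\delta<1$.
Then $|B(U,V)|\lesssim_P\delta^{\sum\gamma_l}$.
Letting $\delta\to0$ gives \eqref{eq:weights}.

Conversely, assume \eqref{eq:weights}.
For a triple $\mathbf e$ of orthonormal bases, let $S(\mathbf e)$ be the set of $(i,j,l)$ with $e''_l\cdot B(e_i,e'_j)\ne0$.
These coefficients stay away from zero in a neighborhood of $\mathbf e$.
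By compactness, there is $c=c(P)>0$ such that, for every triple $\mathbf e$, there is a triple $\tilde{\mathbf e}$ with
\[
|e''_l\cdot B(e_i,e'_j)|\ge c\quad\text{for all }(i,j,l)\in S(\tilde{\mathbf e}).
\]
In \eqref{eq:main}, it suffices to consider ellipsoids $U$ and $V$ inside the unit ball.
Let their semi-axes be $2^{-\alpha_i}e_i$ and $2^{-\beta_j}e'_j$.
Enclose $B(U,V)$ in an ellipsoid of comparable volume, with semi-axes $r_le''_l$.
Then $r_l\ge c\,2^{-\gamma_l}$, where $\gamma_l$ is computed from $S(\tilde{\mathbf e})$.
Thus $|B(U,V)|\gtrsim_P2^{-\sum\gamma_l}$, and \eqref{eq:weights} for $\tilde{\mathbf e}$ bounds the quotient in \eqref{eq:main}.

Finally, there are only finitely many sets $S(\mathbf e)$.
For each of them, $[0,\infty)^{2d}$ splits into finitely many rational polyhedral cones on which $\sum_l\gamma_l$ is linear.
It suffices to check \eqref{eq:weights} on integer generators of these cones.
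This leaves finitely many non-strict linear inequalities in $(1/p,1/q)$ with integer coefficients.

\end{document}
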